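# Tanner's law with the sharp constant in a thin-film equation with slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spreading of a completely wetting droplet in the one-dimensional thin-film equation with a small slip length $b$. We prove that, throughout the range $\log(1/b)\ll t\ll b^{-7}$, every strong solution follows a parabolic cap whose contact points obey Tanner's law, with the constant predicted by formal asymptotics. For a single initial droplet, we prove convergence to the quasi-static model as $b\to0$. We also obtain the Cox–Voinov relation in a mean square sense. The proofs rest on a dissipation estimate for an auxiliary entropy with frozen coefficients.

## 1. Introduction

This paper deals with nonnegative solutions of
$$
u_t+\big(m_b(u)\,u_{xxx}\big)_x=0\quad\text{on }(0,\infty)\times\mathbb R,\qquad m_b(u)=u^3+b^{3-n}u^n, \tag{1.1}
$$
with zero contact angle. The exponent $n\in[1,3)$ is fixed, and $b\in(0,\frac12]$ is a small parameter. The initial datum satisfies
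$$
0\le u_0\in H^1(\mathbb R),\qquad \operatorname{supp}u_0\subset[-1,1],\qquad \int u_0\,dx=\tfrac23 .
$$
Any nontrivial compactly supported datum can be normalized in this way by scaling. Equation (1.1) is formally the gradient flow, with mobility $m_b$, of the energy
$$
E(u)=\frac12\int u_x^2\,dx .
$$
We work with strong solutions, whose definition is recalled in Section 2.

Let $U(x)=\frac12(1-x^2)_+$. The cap $s^{-1}U(x/s)$ has mass $\frac23$ and contact angle $\theta=s^{-2}$. *Tanner's law* predicts that $u$ follows this cap, with
$$
\dot s=\frac{\theta^3}{3\Lambda}=\frac1{3\Lambda s^6},\qquad \Lambda=\log\frac1{bs},\qquad s(0)=1. \tag{1.2}
$$
Throughout, $s(t)$ and $\Lambda(t)$ are defined by (1.2). Our first result confirms the prediction for all data.

**Theorem 1.1 (Tanner's law).** *There are constants $C,\Lambda_*$, depending only on $n$ and $E(u_0)$, with the following property. For every strong solution and every $t\ge0$ with $\Lambda(t)\ge\Lambda_*$, the function $v(x)=s\,u(t,sx)$ satisfies*
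$$
\|v-U\|_{L^\infty}+\|v_x-U_x\|_{L^2}^2+\frac1s\big|\{u(t)>b\}\,\triangle\,(-s,s)\big|\le C\big(s^{-3/10}+\Lambda^{-1/24}\big). \tag{1.3}
$$
*In particular, as $t/\log(1/b)\to\infty$ and $b^7t\to0$,*
$$
|\{u(t)>b\}|=(2+o(1))\left(\frac{49\,t}{3\log\big(1/(b^7t)\big)}\right)^{1/7}. \tag{1.4}
$$

For a single droplet, the law holds from the moment the contact points start to move.

**Theorem 1.2 (Vanishing slip limit).** *Suppose that $u_0>0$ on $(-1,1)$, and let $u_b$ be any strong solution for the parameter $b$. As $b\to0$,*
$$
u_b\big(t\log(1/b),\cdot\big)\longrightarrow\frac1{\bar s(t)}\,U\Big(\frac{\cdot}{\bar s(t)}\Big),\qquad \bar s(t)=\Big(1+\frac73t\Big)^{1/7},
$$
*in $H^1(\mathbb R)$, locally uniformly in $t\in(0,\infty)$.*

Finally, we relate the fluid velocity $V=m_b(u)u_{xxx}/u$ to the local slope. Put
$$
\ell=\sqrt\Lambda+\frac1{3-n}\log\big(1+(u/b)^{3-n}\big),
$$
which is a regularization of $\log(u/b)$.

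**Theorem 1.3 (Cox–Voinov relation).** *If $s(t_2)=2s(t_1)$ and $\Lambda(t_2)\ge\Lambda_*$, then*
$$
\int_{t_1}^{t_2}\!\!\int_{\{u>0\}}\frac{u^2}{m_b(u)}\Big|V+\frac{u_x^3}{3\ell}\Big|^2
\le C\big(s(t_2)^{-3/5}+\Lambda(t_2)^{-1/12}\big)\int_{t_1}^{t_2}\!\!\int_{\{u>0\}}\frac{u^2}{m_b(u)}V^2 .
$$

The integral on the right is the energy dissipation.

Equation (1.1) is the lubrication model for a viscous film driven by surface tension, and $n=2$ corresponds to Navier slip. Without slip, a moving contact line would dissipate energy at an infinite rate [14]. The laws above go back to Voinov [18], Tanner [17], Hocking [13] and Cox [7], who obtained them from experiments and formal asymptotics.

The closest rigorous results are the following. Giacomelli and Otto [10] proved the scaling in (1.4) up to unspecified multiplicative constants. Delgadino and Mellet [8] studied the limit $b\to0$ on the time scale $\log(1/b)$. They derived an effective equation for the apparent support and obtained partial results towards Tanner's law. Precise asymptotics are known for quasi-self-similar profiles [6] and for travelling waves [9, 12]. As far as we know, neither the asymptotic equality (1.4) nor unconditional convergence to the quasi-static motion has been proved for general solutions.

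Our strategy is borrowed from Zinsl's analysis of a Poisson–Nernst–Planck system [19], which builds on [20]; see [15] for an application to thin films with linear mobility. There, the coupling is frozen at the equilibrium to produce an auxiliary entropy. The cross terms in its evolution are absorbed by the dissipation, which gives decay up to an error controlled by the small parameter.

Here we freeze the force created by rescaling to the droplet's frame, and the small parameter is $1/\Lambda$. This force is not a gradient, and it is concentrated near contact points whose positions are unknown. We therefore freeze it as a function of the *mass variable* (for other uses of that variable, see [11]). Its potential then measures the width of the droplet. We split the dissipation into two halves, as in [16], and control the cross term by two estimates with sharp constants. One is a logarithmic version of Bernis' inequalities [2], in the spirit of [10]. The other is of Hardy type.

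The exponents in (1.3) are not expected to be optimal. We treat neither two-dimensional substrates nor the coalescence of separate droplets at times of order $\log(1/b)$.

Section 2 fixes the setting. Section 3 introduces the auxiliary entropy, Section 4 estimates its dissipation, and Section 5 contains the proofs of the theorems.

## 2. Preliminaries

### 2.1. Strong solutions

Integrals involving negative powers, or derivatives of order two or more, are always taken over the positivity set.

**Definition 2.1.** A *strong solution* is a continuous function $u\ge0$ on $[0,\infty)\times\mathbb R$, with $u(0)=u_0$ and $\int u(t)\,dx=\frac23$, that has the following properties.

(a) It is a classical solution in $\{u>0,\ t>0\}$, and $u_t+J_x=0$ in distributions, where $J=m_b(u)u_{xxx}\mathbf 1_{\{u>0\}}$.

(b) For $t_1=0$ and almost every $t_1>0$, and for all $t_2>t_1$,
$$
E(u(t_2))+\int_{t_1}^{t_2}\!\!\int m_b(u)u_{xxx}^2\le E(u(t_1)).
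$$

(c) The function $\mathbf 1_{\{u>0\}}u_x^4/u$ belongs to $L^1_{\rm loc}([0,\infty)\times\mathbb R)$.

Times $t_1$ as in (b) are called *admissible*. Property (c) expresses the zero contact angle condition. Solutions of this kind come from the usual regularization procedure [4, 1, 5]; see [3, 10] for the Cauchy problem. The entropy estimates give (c). They also give strong $L^2$ convergence of the gradients, and hence (b) for almost every $t_1$. We use only (a)–(c), and we do not need uniqueness.

Integrating $(v^{3/2})_x$ shows that every nonnegative $v\in H^1\cap L^1$ satisfies
$$
v(x)^3\le\tfrac92E(v)\min\Big\{\int_{-\infty}^xv,\ \int_x^\infty v\Big\}. \tag{2.1}
$$

### 2.2. Rescaling

Set
$$
\tau=\log s,\qquad v(\tau,x)=s\,u(t,sx),\qquad \varepsilon=bs=e^{-\Lambda},\qquad m=m_\varepsilon .
$$
Then $dt=3\Lambda s^7d\tau$, and
$$
v_\tau+\big(3\Lambda\, m(v)v_{xxx}-xv\big)_x=0. \tag{2.2}
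$$

We write $F'\le f$ if $F(\tau_2)\le F(\tau_1)+\int_{\tau_1}^{\tau_2}f$ for all admissible $\tau_1$ and all $\tau_2>\tau_1$. Since $F-\int f$ is then nonincreasing on a set of full measure, integrating factors can be used as usual. With $E=E(v)$, property (b) becomes
$$
E'\le3E-\mathcal D,\qquad \mathcal D:=3\Lambda\int m(v)v_{xxx}^2\,dx. \tag{2.3}
$$

A *profile* is a nonnegative $v\in H^1(\mathbb R)$ of mass $\frac23$. It is *regular* if it is $C^3$ on $\{v>0\}$, if $\mathcal D<\infty$, and if $v_x^4/v$ is integrable on bounded subsets of $\{v>0\}$. The profile $v(\tau)$ is regular for almost every $\tau$.

We put
$$
A=E(u_0)+3,\qquad \eta=\Lambda^{-1/12}.
$$
Constants $C$, including those in $O(\cdot)$, depend only on $n$ and $A$. We always assume $\Lambda\ge\Lambda_*$, with $\Lambda_*$ sufficiently large.

## 3. The auxiliary entropy

The following formal computation only motivates the definition. The drift in (2.2) corresponds to the force $xv/(3\Lambda m(v))$. Near the right contact point we expect $|v_x|^3\approx\ell/\Lambda$. The mass to the right of $x$ is then $M\approx v^2/(2|v_x|)$, and $\ell\approx\frac12\log(M/\varepsilon^2)$. On this profile the force is approximately
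$$
\frac1{3\Lambda v^2}\approx\frac12\frac{d}{dM}\Big(\frac\ell\Lambda\Big)^{2/3}.
$$

Accordingly, let $\delta=\varepsilon e^{\sqrt\Lambda}$, and define for $0\le\mu\le1$
$$
\lambda(\mu)=\tfrac12\log\big(1+\mu/\delta^2\big),\qquad \lambda_1=\lambda(1),\qquad \chi(\mu)=\big(\lambda(\mu)/\lambda_1\big)^{2/3}.
$$
For $\mu\ge1$ set $\chi=1$ and $\chi'=0$. We have $\lambda_1=\Lambda+O(\sqrt\Lambda)$, and on $(0,1)$
$$
(\mu+\delta^2)\chi'=\frac{1}{3\lambda_1}\chi^{-1/2}. \tag{3.1}
$$
Concavity of $\lambda$ and direct evaluation give
$$
\chi(\mu)\ge\mu^{2/3}\ \text{ on }[0,1],\qquad \chi(1/\Lambda)\ge1-C\eta,\qquad \chi(\varepsilon^{3/2})\ge\tfrac14. \tag{3.2}
$$

For a profile $v$, define
$$
\mu_\pm(x)=3\int_{\pm(y-x)>0}v(y)\,dy,\qquad R_\pm=\int\big[\chi(\mu_\pm(x))-\mathbf 1_{\{\pm x<0\}}\big]dx .
$$
The numbers $R_+$ and $-R_-$ are the apparent contact points. They are averages of quantiles of $v$, so they are affine along Wasserstein geodesics. Put $\mu=\min(\mu_+,\mu_-)$. Since $\mu_++\mu_-=2$, the apparent half-width and centre are
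$$
S=\frac{R_++R_-}2=\frac12\int\chi(\mu(x))\,dx,\qquad Z=\frac{R_+-R_-}2 .
$$
The auxiliary entropy is
$$
\mathcal L=E+S-\tfrac43 .
$$

Let $I=[-x_-,x_+]$ be the interval $\{\mu\ge1/\Lambda\}$. The mass outside $I$ is less than $1/\Lambda$.

**Proposition 3.1 (Properties of $\mathcal L$).** *Let $v$ be a profile with $E+S\le A$.*

*(a) One has $|I|\le2S+C\eta$ and $x_\pm\le R_\pm+C\eta$.*

*(b) One has $\mathcal L\ge-C\eta$ and $|E-\frac13|+|S-1|\le C(\mathcal L_++\eta)^{1/2}$, where $\mathcal L_+=\max(\mathcal L,0)$.*

*(c) One has*
$$
\|v-U\|_{L^\infty}+\|v_x-U_x\|_{L^2}^2+|\{v>\varepsilon\}\,\triangle\,(-1,1)|\le C\big((\mathcal L_++\eta)^{1/2}+|Z|\big).
$$

*Proof.* (a) On $I$ we have $\chi(\mu)\ge1-C\eta$, which bounds $|I|$. Let $T_\pm\ge0$ be the integral of $\chi(\mu)$ over $\{\pm x>x_\pm\}$. Then
$$
R_\pm=x_\pm+T_\pm+O(\eta). \tag{3.3}
$$

(b) Let $c$ and $r$ be the centre and half-length of $I$. By (2.1), $v\le C$ everywhere, and $v\le C\eta$ outside the interior of $I$. In particular, $1/C\le r\le C$. Let $P(x)=r^{-1}U((x-c)/r)$. Then $E(P)=1/(3r^3)$, and
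$$
\int v_xP_x=r^{-3}\int_Iv-r^{-2}\big(v(x_+)+v(-x_-)\big)=\frac2{3r^3}+O(\eta).
$$
Together with (3.3), this gives
$$
\mathcal L=\frac12\|v_x-P_x\|_{L^2}^2+\Big(\frac1{3r^3}+r-\frac43\Big)+\frac{T_++T_-}2+O(\eta). \tag{3.4}
$$
The bracket is at least $(r-1)^2/C$, and (b) follows.

(c) By (3.3), $|c|\le|Z|+T_++T_-+C\eta$. Moreover,
$$
\|v-P\|_{L^\infty}\le C\eta+C\|v_x-P_x\|_{L^2},\qquad \|P-U\|_{L^\infty}+\|P_x-U_x\|_{L^2}^2\le C(|r-1|+|c|).
$$
With (3.4), this bounds the first two terms.

The part of $(-1,1)$ where $v\le\varepsilon$ has measure at most $C(\varepsilon+\|v-U\|_{L^\infty})$. The set $\{v>\varepsilon,\ \mu<\varepsilon^{3/2}\}$ has measure at most $\varepsilon^{1/2}$. By (3.2), the set $\{\mu\ge\varepsilon^{3/2}\}\setminus I$ has measure at most $4(T_++T_-)$. These three facts bound the last term. ∎

## 4. Dissipation of the auxiliary entropy

In this section, $v$ is a regular profile with $E+S\le A$. In rescaled variables,
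$$
\ell=\ell(v)=\sqrt\Lambda+\int_0^v\frac{y^2}{m(y)}\,dy,\qquad \sqrt\Lambda\le\ell\le\sqrt\Lambda+C+\log_+(v/\varepsilon). \tag{4.1}
$$
Define
$$
\mathcal R=3\Lambda\int m\Big(v_{xxx}+\frac{v\,v_x^3}{3\ell m}\Big)^2,\qquad
G=\frac{15}2\int v\,v_x^2v_{xx}^2,\qquad
B=\frac\Lambda3\int\frac{\ell'}{\ell^2}v_x^6 .
$$
Let $\mathcal D_\pm$ and $B_\pm$ be *twice* the contributions of the half-lines $\{\mu_\pm<1\}$ to $\mathcal D$ and $B$. Thus $\mathcal D=\frac12(\mathcal D_++\mathcal D_-)$, and likewise for $B$. The cross terms in the evolution of $\mathcal L$ will be
$$
W_\pm=9\Lambda\int\chi'(\mu_\pm)\,m(v)|v_{xxx}|\,dx .
$$
The normalizations are such that $\mathcal D_\pm$, $G$, $B_\pm$ and $W_\pm$ formally equal $1$ on the expected profile.

**Lemma 4.1 (Bernis-type estimate).** *One has $\mathcal D\ge\mathcal R+(1-C\eta)\big(\frac45G+\frac15B\big)$.*

*Proof.* Let $\psi(v)=v/\ell(v)$. The function $v\ell'=v^3/m$ is nondecreasing and at most $1$. Hence
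$$
-\psi''\ge\frac{\ell'}{\ell^2}\Big(1-\frac2\ell\Big),\qquad \frac{\psi^2}m=\frac{\ell'}{\ell^2}.
$$
Set $\Gamma=\psi v_x^3v_{xx}-\frac15\psi'v_x^5$, so that
$$
\Gamma_x=\psi v_x^3v_{xxx}+3\psi v_x^2v_{xx}^2-\tfrac15\psi''v_x^6 .
$$
Expanding the square and using $\frac2{15}-\frac19=\frac1{45}$, we find on $\{v>0\}$
$$
m v_{xxx}^2+\frac23\Gamma_x\ge m\Big(v_{xxx}+\frac{\psi v_x^3}{3m}\Big)^2+\frac2\ell v\,v_x^2v_{xx}^2+\frac1{45}\Big(1-\frac{12}\ell\Big)\frac{\ell'}{\ell^2}v_x^6. \tag{4.2}
$$

We claim that $\limsup\Gamma\ge0$ at the left end of each component of $\{v>0\}$. Suppose instead that $\Gamma\le-c<0$ near that end. Then $v_x$ does not vanish there, so it is positive, and $v$ can serve as the independent variable. We obtain
$$
\frac d{dv}\Big(\frac{v_x^5}\psi\Big)\le-\frac{5c}{\psi^2},\qquad\text{hence}\qquad v_x^5\ge5c\,\psi(v)\int_v^{v_1}\psi^{-2}
$$
for some $v_1>0$. The last expression tends to $5c\sqrt\Lambda$ as $v\to0$. So the endpoint is finite and $v_x^4/v$ is not integrable near it, contradicting regularity. By reflection, $\liminf\Gamma\le0$ at the right end.

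We may therefore integrate (4.2) over each component and discard the boundary terms. The lemma follows because $\sqrt\Lambda\le\ell\le(1+C\eta)\Lambda$. ∎

In particular, $\mathcal R\le\mathcal D$ and $G+B\le C\mathcal D$.

**Lemma 4.2 (Hardy-type estimate).** *One has $W_\pm^2\le\mathcal D_\pm\big(B_\pm^{1/5}+C\eta(1+B_\pm)\big)$.*

*Proof.* All integrals are over the half-line $\{\mu_\pm<1\}$. There we write $d\mu=3v\,dx$ and $d\chi=\chi'(\mu)\,d\mu$. Both are probability measures. Let $f=\max(v,\delta)^2$. Since $n\ge1$, the function $m(v)/v$ is nondecreasing, and so $m(v)/v\le(1+\eta)f$. By the Cauchy–Schwarz inequality,
$$
W_\pm^2\le(1+\eta)\mathcal D_\pm Y,\qquad Y:=\frac92\Lambda\int f\chi'^2\,d\mu. \tag{4.3}
$$

Let $\Omega(\mu)=\int_\mu^1\chi'^2$. By (3.1), $(\mu+\delta^2)\chi'$ is decreasing, so $\Omega\le(\mu+\delta^2)\chi'^2$. Also,
$$
\delta^2\Omega(0)=\frac29\lambda_1^{-4/3}\int_0^{\lambda_1}\lambda^{-2/3}e^{-2\lambda}\,d\lambda\le C\Lambda^{-4/3}.
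$$
In particular, $Y<\infty$. Write $f-\delta^2$ as the integral of $f_x$ from infinity and apply Fubini's theorem. Since $|f_x|\,dx=\frac23|v_x|\mathbf 1_{\{v>\delta\}}\,d\mu$, we get
$$
Y\le C\eta+3\Lambda\int_{\{v>\delta\}}|v_x|(\mu+\delta^2)\chi'^2\,d\mu. \tag{4.4}
$$

Factor the integrand as
$$
\frac{|v_x|}{f^{1/6}\ell^{1/3}}\cdot\big(f\chi'^2\big)^{1/6}\cdot\ell^{1/3}(\mu+\delta^2)\chi'^{5/3},
$$
and use Hölder's inequality with exponents $6,6,\frac32$. On $\{v>\delta\}$ we have $1/v\le(1+\eta)\ell'$. Hence the three resulting integrals are at most
$$
\frac{9(1+\eta)B_\pm}{2\Lambda},\qquad \frac{2Y}{9\Lambda},\qquad \frac{N}{3^{3/2}\lambda_1},\qquad\text{where } N=\int_{\{v>\delta\}}\Big(\frac{\ell(v)}{\lambda(\mu)}\Big)^{1/2}d\chi .
$$
Thus (4.4) becomes
$$
Y\le C\eta+(1+C\eta)N^{2/3}(B_\pm Y)^{1/6}. \tag{4.5}
$$

To bound $N$, put $g=f/(\mu+\delta^2)$. By (3.1), $\int g\chi^{-1/2}d\chi\le CY$. For $v>\delta$ we have
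$$
\log(v/\varepsilon)=\sqrt\Lambda+\lambda+\tfrac12\log g,
$$
so (4.1) gives $\ell\le\lambda+C\sqrt\Lambda+g^{1/2}$. Since $\lambda=\lambda_1\chi^{3/2}$,
$$
N\le1+\lambda_1^{-1/2}\int\big(C\Lambda^{1/4}+g^{1/4}\big)\chi^{-3/4}\,d\chi\le1+C\eta(1+Y^{1/4}).
$$
The last step uses Hölder's inequality and $\int\chi^{-5/6}d\chi=6$. Inserting this into (4.5) and using Young's inequality,
$$
Y\le\tfrac16Y+\tfrac56B_\pm^{1/5}+C\eta(1+B_\pm+Y).
$$
We absorb $Y$ on the left and return to (4.3). ∎

Next we compare the bulk of $v$ with a family of parabolic caps.

**Lemma 4.3 (Estimate of the energy).** *Let $\rho_j$ be the half-lengths of the components $I_j$ of $\{v>\eta^3\}$. There are numbers $\theta_j\ge0$ such that*
$$
\sum\rho_j\le S+C\eta,\qquad \sum\theta_j\rho_j^2\le1,\qquad \sum\theta_j^5\le G+C\eta\mathcal D, \tag{4.6}
$$
$$
3E\le\sum\theta_j^2\rho_j+C\eta(1+\mathcal D). \tag{4.7}
$$
*Consequently,*
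$$
9E\le G+S+1+C\eta(1+\mathcal D). \tag{4.8}
$$

*Proof.* Put $h=\eta^3$ and $p=(-v_{xx})_+$. At each end of a component of $\{v>0\}$, we have $\log v\to-\infty$. Hence any function $\Phi$ with $\int|\Phi v_x|/v<\infty$ tends to zero along some sequence approaching that end. This applies to $\Phi=v^2v_xp^2$ and to $\Phi=\min(v,h)v_x$, and it justifies the two integrations below.

Integrating $(v^2v_xp^2)_x=2vv_x^2p^2-v^2p^3-2v^2v_xp\,v_{xxx}$ gives
$$
\frac{15}4\int v^2p^3\le G+CG^{1/2}(\mathcal D/\Lambda)^{1/2}\le G+C\eta\mathcal D. \tag{4.9}
$$

*The thin region.* By (3.2),
$$
\int_{\mathbb R\setminus I}v^{1/2}\le(2S)^{1/2}\Big(\int_{\mathbb R\setminus I}\frac v{\chi(\mu)}\Big)^{1/2}\le C\Big(\int_0^{1/\Lambda}\mu^{-2/3}d\mu\Big)^{1/2}\le C\eta^2 .
$$
Hence $\int\min(v,h)^{1/2}\le C\eta^{3/2}$. Integrating $(\min(v,h)v_x)_x$ and using (4.9), we obtain
$$
\int_{\{v\le h\}}v_x^2\le\int\min(v,h)\,p\le\Big(\int v^2p^3\Big)^{1/3}\Big(\int\min(v,h)^{1/2}\Big)^{2/3}\le C\eta(1+\mathcal D). \tag{4.10}
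$$

*The thick region.* We have $|\{v>h\}|\le|I|+1/(\Lambda h)$, which gives the first bound in (4.6). Let $a_j$ and $a_j+\beta_j$ be the infimum and supremum of $p$ on $I_j$. Set $\theta_j=a_j\rho_j$. Since $\beta_j^2\le2\rho_j\int_{I_j}v_{xxx}^2$,
$$
\sum\beta_j^2\rho_j^3\le\frac{C\mathcal D}{\Lambda h^3}=C\eta^3\mathcal D. \tag{4.11}
$$
Let $Q_j$ solve $-Q_j''=1$ on $I_j$ with zero boundary values. Then $\int Q_j=\frac23\rho_j^3$ and $\int Q_j^2=\frac4{15}\rho_j^5$. By comparison,
$$
a_jQ_j\le v-h\le(a_j+\beta_j)Q_j,
$$
where the lower bound is trivial if $a_j=0$. Therefore
$$
\frac32\int_{I_j}v\ge\theta_j\rho_j^2,\qquad \frac{15}4\int_{I_j}v^2p^3\ge\theta_j^5,
$$
and the remaining bounds in (4.6) follow. Furthermore,
$$
\frac32\int_{I_j}v_x^2\le\frac32\int_{I_j}(v-h)p\le(a_j+\beta_j)^2\rho_j^3\le(1+\eta)\theta_j^2\rho_j+\frac2\eta\beta_j^2\rho_j^3 .
$$
The arithmetic-geometric mean inequality gives $3\theta_j^2\rho_j\le\theta_j^5+\rho_j+\theta_j\rho_j^2$. Summing over $j$ and using (4.6), (4.10) and (4.11) proves (4.7) and (4.8). ∎

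The three lemmas combine into the main estimate. The parameter $\gamma$ will be used to locate the centre of the droplet.

**Proposition 4.4 (Absorption of the cross terms).** *For $|\gamma|\le\frac12$,*
$$
3E-\mathcal D-S+\frac{1+\gamma}2W_++\frac{1-\gamma}2W_-\le-\frac35\mathcal L-\frac12\mathcal R+C(\eta+\gamma^2). \tag{4.12}
$$

*Proof.* Lemmas 4.1 and 4.2 imply
$$
W_\pm\le C\mathcal D^{3/5}+C\sqrt\eta\,(1+\mathcal D). \tag{4.13}
$$
Since $\mathcal R\le\mathcal D$ and $E+S\le A$, inequality (4.12) holds whenever $\mathcal D$ exceeds a suitable constant. We may thus assume $\mathcal D\le C$, so that all error terms are $O(\eta)$.

By Lemma 4.2 and two applications of Young's inequality,
$$
\begin{aligned}
(1\pm\gamma)W_\pm&\le\tfrac12\mathcal D_\pm+\tfrac12(1\pm\gamma)^2B_\pm^{1/5}+C\eta\\
&\le\tfrac12\mathcal D_\pm+\tfrac1{10}B_\pm+\tfrac25(1\pm\gamma)^{5/2}+C\eta .
\end{aligned}
$$
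Average over the two signs, then apply Lemma 4.1 and (4.8). Up to errors $C(\eta+\gamma^2)$ at each step, the left side of (4.12) is at most
$$
\begin{aligned}
3E-S+\tfrac25-\tfrac12\mathcal D+\tfrac1{10}B
&\le3E-S+\tfrac25-\tfrac25G-\tfrac12\mathcal R\\
&\le3E-S+\tfrac25-\tfrac25(9E-S-1)-\tfrac12\mathcal R .
\end{aligned}
$$
The last expression equals $-\frac35\mathcal L-\frac12\mathcal R$. ∎

## 5. Convergence to the parabolic cap

### 5.1. Boundedness and decay of the auxiliary entropy

We now evaluate the functionals along a strong solution. The function $\chi$ depends on time through $\Lambda$.

**Lemma 5.1.** *The functions $R_\pm$ are locally bounded, $W_\pm$ are locally integrable, and $R_\pm'\le-R_\pm+W_\pm$.*

*Proof.* Estimate (4.3) does not require $E+S\le A$, and $v$ is bounded locally in time. Hence $W_\pm\in L^2_{\rm loc}$.

The parameter $\delta$ increases with time, and $y\mapsto\log\log(1+e^y)$ is concave. Therefore $\chi(\mu)$ is nonincreasing in time for each fixed $\mu$.

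In the original variables, put $\hat\mu(t,x)=3\int_x^\infty u(t,y)\,dy$. Since $J\in L^2$, the equation gives $\hat\mu_t=3J$. Thus, for $a\in(0,1)$ and almost every $x$, the function $t\mapsto\chi(\max(\hat\mu,a))$ is absolutely continuous, with derivative at most $3\chi'(\hat\mu)|J|$. Integrate in time, let $a\to0$, and integrate in $x$. After rescaling, the result is
$$
e^{\tau_2}R_+(\tau_2)\le e^{\tau_1}R_+(\tau_1)+\int_{\tau_1}^{\tau_2}e^\tau W_+\,d\tau .
$$
The argument for $R_-$ is the same. Local boundedness follows from $|R_\pm(0)|\le1$ and $R_++R_-\ge0$. ∎

**Proposition 5.2 (Decay of $\mathcal L$).** *As long as $\Lambda\ge\Lambda_*$, one has $E+S\le A$. For admissible $\tau_1$ and $\tau\ge\tau_1$, set*
$$
\omega(\tau)=e^{-\frac35(\tau-\tau_1)}\mathcal L_+(\tau_1)+\eta(\tau).
$$
*Then*
$$
\mathcal L(\tau)+\frac12\int_{\tau_1}^\tau e^{-\frac35(\tau-\tau')}\mathcal R\,d\tau'\le C\omega(\tau), \tag{5.1}
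$$
$$
|Z(\tau)|\le e^{\tau_1-\tau}|Z(\tau_1)|+C\omega(\tau)^{1/2}. \tag{5.2}
$$

*Proof.* On any interval where $E+S\le A$, inequality (2.3), Lemma 5.1 and Proposition 4.4 give
$$
(\mathcal L+\gamma Z)'\le-\tfrac35\mathcal L-\gamma Z-\tfrac12\mathcal R+C(\eta+\gamma^2). \tag{5.3}
$$
Since $\eta$ increases with time, the choice $\gamma=0$ yields
$$
\mathcal L(\tau)+\frac12\int_{\tau_1}^\tau e^{-\frac35(\tau-\tau')}\mathcal R\,d\tau'\le e^{-\frac35(\tau-\tau_1)}\mathcal L(\tau_1)+C\eta(\tau).
$$
Take $\tau_1=0$ and recall that $S(0)\le1$. For large $\Lambda_*$, we obtain the improved bound $E+S\le A-1$. By (2.3) and Lemma 5.1, the value of $E+S$ shortly after an admissible time exceeds its value at that time by less than $1$, locally uniformly. A continuation argument therefore gives $E+S\le A$ throughout, and (5.1) follows.

Now multiply (5.3) by $e^\tau$ and integrate. Using $-C\eta\le\mathcal L\le C\omega$, we find
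$$
\gamma\big(Z(\tau)-e^{\tau_1-\tau}Z(\tau_1)\big)\le C\big(\omega(\tau)+\gamma^2\big).
$$
Choosing $\gamma$ as a small multiple of $\pm\omega(\tau)^{1/2}$ proves (5.2). ∎

*Proof of Theorem 1.1.* For $\tau_1=0$ we have $\omega\le C(s^{-3/5}+\Lambda^{-1/12})$ and $|Z(0)|\le1$. Thus (1.3) follows from Propositions 5.2 and 3.1(c).

Integrating (1.2) gives
$$
\tfrac37s^7\big(\Lambda+\tfrac17\big)=t+\tfrac37\big(\log\tfrac1b+\tfrac17\big).
$$
In the stated limit, it follows that $s\to\infty$, $\Lambda\to\infty$, $t\sim\frac37s^7\Lambda$ and $\log(1/(b^7t))\sim7\Lambda$. This proves (1.4). ∎

*Proof of Theorem 1.3.* The two integrals equal $\int e^{-3\tau}\mathcal R\,d\tau$ and $\int e^{-3\tau}\mathcal D\,d\tau$, taken over an interval of length $\log2$. Put $\bar\omega=s(t_2)^{-3/5}+\Lambda(t_2)^{-1/12}$. Since $\mathcal R\le\mathcal D$, we may assume that $\bar\omega$ is small.

Then $E$ is close to $\frac13$ and $S$ is close to $1$ on this interval, by (5.1) and Proposition 3.1(b). Hence (4.8) gives $\mathcal D\ge1/C$ almost everywhere on it. On the other hand, (5.1) and $\mathcal L\ge-C\eta$ give $\int\mathcal R\,d\tau\le C\bar\omega$. ∎

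### 5.2. The vanishing slip limit

Assume from now on that $u_0>0$ on $(-1,1)$. We must show that $\mathcal L$ becomes small before the contact points move. A local entropy estimate of the type introduced in [1, 5] prevents the droplet from splitting. We include its proof because uniformity in $b$ matters. Let
$$
\phi(x)=\inf_y\big(u_0(y)^{1/8}+|x-y|\big).
$$
This function is $1$-Lipschitz, is positive exactly on $(-1,1)$, and satisfies $\phi^4\le u_0^{1/2}$.

**Lemma 5.3.** *For all $T>0$, one has $\int_0^T\!\int\phi^4u^{-3/2}u_x^4\le C(1+T)$.*

*Proof.* Let $\vartheta$ be a smooth nondecreasing cutoff, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $\alpha,\nu\in(0,1)$, set
$$
h(y)=\big(\sqrt{y+\alpha}-\sqrt\alpha\big)\vartheta(y/\nu),\qquad H''=h/m_b,\qquad H(1)=H'(1)=0 .
$$
Since $h\le\sqrt y$, we have $0\le H(y)\le C(1+y^{-1/2})$ on the range of $u$. For $y\le z$ we have $m_b(y)^{1/2}/m_b(z)\le y^{1/2}z^{-2}$. Hence $|H'(u)|m_b(u)^{1/2}\le C$.

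The function $H$ is affine near $0$, so the chain rule follows from Definition 2.1(a). With $\zeta=\phi^4$, integration by parts gives
$$
\frac d{dt}\int\zeta H(u)=\int\zeta_xH'J+\int\Big[-\zeta hu_{xx}^2-\zeta_xhu_xu_{xx}+\frac13\zeta h''u_x^4+\frac13\zeta_xh'u_x^3\Big].
$$
The time integral of the first term is at most $C\sqrt T$, and $\int\zeta H(u_0)\le C$. The first two terms in the bracket sum to at most $4\phi^2hu_x^2$.

For fixed $\alpha$, the quantities $|h'(u)|$ and $u|h''(u)|$ are bounded uniformly in $\nu$. By Definition 2.1(c), we can therefore let $\nu\to0$. With $u_\alpha=u+\alpha$, we obtain
$$
\frac1{12}\int_0^T\!\!\int\phi^4u_\alpha^{-3/2}u_x^4\le C(1+\sqrt T)+C\int_0^T\!\!\int\big(\phi^2u_\alpha^{1/2}u_x^2+\phi^3u_\alpha^{-1/2}|u_x|^3\big).
$$
By Young's inequality, the last integral can be absorbed at the cost of $C\int_0^T\!\int_{-1}^1u_\alpha^{5/2}\le CT$. Finally, let $\alpha\to0$. ∎

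*Proof of Theorem 1.2.* Fix a large integer $k$. Below, $o(1)$ refers to $b\to0$ with $k$ fixed, and $C$ is independent of $k$.

*Choice of a time.* By (2.3), $\int_0^1\mathcal D\,d\tau\le C$. So there is $\sigma\in\{2^{-k},\dots,2^{-2k}\}$ with $\int_{\sigma/2}^\sigma\mathcal D\,d\tau\le C/k$. For $\tau\le1$, the derivative $dt/d\tau$ is comparable to $\log(1/b)$. By Lemma 5.3, we can thus choose an admissible $\tau_b\in(\sigma/2,\sigma)$ at which $v$ is regular and
$$
\mathcal D\le\frac C{k\sigma},\qquad \int\phi^4u^{-3/2}u_x^4\,dx\le\frac C\sigma. \tag{5.4}
$$
Lemma 5.1, (4.13) and Hölder's inequality give
$$
R_\pm(\tau_b)\le1+C\sigma^{2/5}+o(1). \tag{5.5}
$$

*The droplet has not split.* Let $t_b$ correspond to $\tau_b$. Along a subsequence of any sequence $b\to0$, the number $\sigma$ is constant and $u_b(t_b)$ converges locally uniformly to some $w\in H^1\cap L^1$. By (5.5) and Proposition 3.1(a), the mass of $u_b(t_b)$ outside $(-1,1)$ is at most $C\sigma^{2/5}+o(1)$. For large $k$, therefore, $w$ does not vanish identically on $(-1,1)$.

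By (5.4), $\int u^3u_{xxx}^2\to0$ at time $t_b$. Hence $w$ is a quadratic polynomial on each component of $\{w>0\}$. As $w$ is integrable, each component is bounded and its endpoints are simple zeros of that polynomial. But (5.4) also gives $w^{5/8}\in W^{1,4}_{\rm loc}(-1,1)$, which excludes such an endpoint in $(-1,1)$. Thus $w>0$ on $(-1,1)$.

*Smallness of $\mathcal L$.* Apply Lemma 4.3 at time $\tau_b$. By the previous step, one component has $\rho_1\ge e^{-\sigma}-o(1)$. By (4.6) and (5.5),
$$
|S-1|+|Z|+\sum_{j\ne1}\rho_j\le C\sigma^{2/5}+o(1).
$$
Moreover, $\theta_1\le\rho_1^{-2}$, and $\theta_j^5\le C/(k\sigma)$ for all $j$. So (4.7) gives
$$
3E\le\rho_1^{-3}+C(k\sigma)^{-2/5}\sigma^{2/5}+o(1)\le1+Ck^{-2/5}+o(1).
$$
Since the original sequence was arbitrary,
$$
\limsup_{b\to0}\big(\mathcal L_+(\tau_b)+|Z(\tau_b)|\big)\le Ck^{-2/5}.
$$

*Conclusion.* Apply Proposition 5.2 with $\tau_1=\tau_b\le2^{-k}$. Let $b\to0$ and then $k\to\infty$. We find that $\mathcal L_+$ and $Z$ tend to zero, locally uniformly in $\tau\in(0,\infty)$. By Proposition 3.1(c) and conservation of mass, $v(\tau)\to U$ in $H^1(\mathbb R)$ with the same uniformity. Finally, (1.2) shows that $s(t\log(1/b))\to\bar s(t)$ locally uniformly. Undoing the rescaling completes the proof. ∎
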